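\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\proofof}[1]{\bigskip\noindent{\sc Proof of #1.\ }}
\newcommand{\done}{ $\square$ \bigskip}

\title{Characterization of the metric transforms of $L_p$ \\
       that embed in $L_p$, for $1<p<2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $1<p<2$ and let $\omega$ be a concave metric transform.
We show that $L_p$ with the metric $\omega(\|y-z\|)$
has a bi-Lipschitz embedding in $L_p$ if and only if
$(\omega(t)/t)^p$ is equivalent to a convex function of $\log t$,
and we find the least distortion up to a factor depending only on $p$.
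The case $\omega(t)=\min(t,1)$ answers in the negative
a question raised by Mendel and Naor in 2004.
\end{abstract}

\bigskip
\noindent
{\bf Mathematics Subject Classification (MSC 2020) codes:}
46B85 (Primary);
26A48, 30L05, 46E30, 60E07 (Secondary).

\clearpage

A function $\omega\colon [0,\infty)\to[0,\infty)$ is called a
{\em metric transform}\/ if it is continuous, nondecreasing and concave,
with $\omega(0)=0$ and $\omega\not\equiv 0$.
If $(\M,d)$ is a metric space, then $\omega\circ d$ is again a metric,
and we denote the resulting space by $\omega(\M)$.
The basic examples are the {\em snowflakes}\/ $\omega(t)=t^\alpha$
with $0<\alpha<1$ and the {\em truncations}\/ $\omega(t)=\min(t,R)$.
Write $L_p=L_p[0,1]$, and let $c_p(\M)$ be the infimum of those $D$
for which some map $F\colon\M\to L_p$ satisfies
\begin{equation}
   d(y,z) \;\le\; \|F(y)-F(z)\| \;\le\; D\, d(y,z)
   \qquad\hbox{for all } y,z\in\M \;.
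\end{equation}
We say that $\M$ {\em embeds}\/ in $L_p$ if $c_p(\M)<\infty$.
Two positive functions are {\em equivalent}\/ if their ratio
is bounded away from $0$ and $\infty$.

For which $\omega$ does $\omega(L_p)$ embed in $L_p$?
When $p=2$ the answer comes from Schoenberg's theorem \cite{Schoenberg_38a}:
the space $\omega(L_2)$ is isometric to a subset of Hilbert space
exactly when $x\mapsto\omega(\sqrt{x})^2$ is a Bernstein function,
i.e.\ has a completely monotone derivative.
Up to equivalence this is no restriction at all.
Indeed, suppose that $G\ge0$ is nondecreasing on $(0,\infty)$,
that $G(x)/x$ is nonincreasing, and that $G(0+)=0$.
Then there are a constant $b\ge0$ and a measure $\nu\ge0$ such that\footnote{
   The middle expression is the least concave majorant of $G$,
   and $-\nu$ is its second derivative.
   See \cite[Chapter~2, Section~5]{Bennett_88} for the factor 2.
}
\begin{equation}
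   G(x) \;\le\; bx \,+ \int\limits_{(0,\infty)} \! \min(x,\sigma)\,d\nu(\sigma)
   \;\le\; 2\,G(x) \;.
 \label{eq.majorant}
\end{equation}
Moreover, $\min(x,\sigma)$ lies between the Bernstein function
$x\sigma/(x+\sigma)$ and twice that function.
So every $\omega(L_2)$ embeds in $L_2$.
Likewise every $\omega(L_1)$ embeds in $L_1$,
because Bernstein functions preserve isometric embeddability in $L_1$.\footnote{
   This is due to Assouad: see \cite[Chapter~9]{Deza_97}.
   Truncations of $L_1$ are used in \cite{Mendel_15}
   in the study of expanders with respect to Hadamard spaces.
}
For $p>2$, on the other hand, the truncations of $L_p$ embed in no $L_q$
with $q<\infty$ \cite[Section~5]{Mendel_04}.

In the range $1<p<2$, Mendel and Naor \cite{Mendel_04} proved in 2004
that every metric transform becomes admissible
after an arbitrarily small change in one of the exponents:

\begin{theorem}
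 \label{thm.MN}
{\bf \cite[Section~5]{Mendel_04}} \
Let $1<p<2$, and let $\omega$ be a metric transform.  Then:
\begin{itemize}
   \item[(a)] $\omega(L_p)$ embeds in $L_q$ for every $q\in[1,p)$.
   \item[(b)] $L_p$ with the metric $\omega(\|y-z\|^{1-\epsilon})$
      embeds in $L_p$ for every $\epsilon\in(0,1)$.
\end{itemize}
\end{theorem}

Their embeddings are complex exponentials of $p$-stable random variables.\footnote{
   Bartal and Gottlieb \cite{Bartal_14} later used maps of this kind
   for dimension reduction in $\ell_p$.
}
The $p$th moment of such a variable diverges logarithmically,
so at $q=p$ and $\epsilon=0$ the construction stretches
a small distance $t$ by a factor of order $(\log 1/t)^{1/p}$.
Mendel and Naor left open whether the truncation of $L_p$ embeds in $L_p$.
Their argument for $p>2$ rests on the fact that $L_p$ then has
no uniform embedding in Hilbert space, and this is false for $p\le2$.
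Theorem~\ref{thm.MN} also shows that any obstruction
has to be finer than every power of the distance.

Our purpose here is to find this obstruction, and thereby to determine
all the admissible transforms for $1<p<2$.
The main tool is an inequality for the increments of a function
along a simple random walk on a high-dimensional torus
(Proposition~\ref{prop.walk} below).
These increments can be expressed through Hausdorff moment sequences
in the number $k$ of steps, which allows us to separate off
the part that grows linearly in $k$.
The remainder turns out to be controlled by the partial derivatives
whose size is near the upper $(1/k)$-quantile of all the partial derivatives.
Widely separated values of $k$ thus draw on different parts of the gradient,
and their costs add up.

To state the result, let us associate to $\omega$ the function
\begin{equation}
   w(x) \;=\; \frac{\omega(x^{1/p})^p}{x} \qquad (x>0) \;,
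 \label{def.w}
\end{equation}
so that $(\omega(t)/t)^p=w(t^p)$.
Then $w(x)$ is nonincreasing, while $x\,w(x)$ is nondecreasing
and tends to zero as $x\downarrow0$.
The failure of $w$ to be convex in $\log x$ is measured by
\begin{equation}
   \Lambda_p(\omega) \;=\;
   \sup_{0<x_0<x_1} \; \sup_{0<\theta<1} \;
   \frac{w(x_0^{\theta}\,x_1^{1-\theta})}
        {\theta\, w(x_0) + (1-\theta)\, w(x_1)}
   \;\in\; [1,\infty] \;.
 \label{def.Lambda}
\end{equation}
Throughout the paper, $C$ denotes a finite positive constant that depends only
on $p$ and may change from line to line,
and $A\asymp B$ means $A/C\le B\le CA$.

\begin{theorem}
 \label{thm.main}
Let $1<p<2$, let $\omega$ be a metric transform,
and define $w$ by \eqref{def.w}.
Each of the following conditions implies the other two:
\begin{itemize}
   \item[(a)] $\omega(L_p)$ embeds in $L_p$.
   \item[(b)] $\Lambda_p(\omega)<\infty$; that is,
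      $w$ is equivalent to a convex function of $\log x$.
   \item[(c)] $w$ is equivalent to a function of the form
\begin{equation}
   h(x) \;=\; a \,+ \int\limits_{(0,\infty)} \!
        \log\Bigl(1+\frac{\sigma}{x}\Bigr)\, d\nu(\sigma)
   \qquad (a\ge0,\ \nu\ge0) \;.
 \label{def.h}
\end{equation}
\end{itemize}
Moreover,
\begin{equation}
   c_p(\omega(L_p)) \;\asymp\; c_p(\omega(\ell_p))
   \;\asymp\; \Lambda_p(\omega)^{1/p} \;.
 \label{eq.distortion}
\end{equation}
\end{theorem}

Applying \eqref{eq.majorant} to $x\,w(x)$, we see that $w$ is always
equivalent to a Stieltjes function $a+\int d\mu(\sigma)/(x+\sigma)$
with $\mu\ge0$.
Since $\log(1+\sigma/x)=\int_0^\sigma dv/(x+v)$,
condition (c) asks that $\mu$ can be chosen
to have a {\em nonincreasing density}\/.\footnote{
   In the terminology of \cite[Chapter~8]{Schilling_12},
   $x\mapsto h(1/x)$ is then a Thorin--Bernstein function.
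}
This requirement is what distinguishes the interval $1<p<2$
from its two endpoints.  It has the following consequences:

\begin{corollary}
 \label{cor.main}
Let $1<p<2$.
\begin{itemize}
   \item[(a)] If $\omega(L_p)$ embeds in $L_p$, then either $\omega(t)$
      is equivalent to $t$, or else
\begin{equation}
   \liminf_{t\downarrow0} \, \frac{\omega(t)}{t\,(\log 1/t)^{1/p}} \;>\; 0 \;.
\end{equation}
      In particular, no truncation of $L_p$ embeds in $L_p$.
   \item[(b)] Let $R\ge16$ and $\omega_R(t)=\min(t,R)$.
      As $\M$ ranges over the subsets of $L_p$ whose distinct points
      are at distance at least $1$, we have
\begin{equation}
   \sup_{\M} \, c_p(\omega_R(\M)) \;\asymp\;
   \Bigl( \frac{\log R}{\log\log R} \Bigr)^{1/p} \;.
\end{equation}
   \item[(c)] Every bounded Lipschitz map $F\colon\ell_p\to L_p$ satisfies
\begin{equation}
   \inf\bigl\{ \|F(y)-F(z)\| \colon\, \|y-z\|\ge s_0 \bigr\} \;=\; 0
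   \qquad\hbox{for all } s_0>0 \;.
 \label{eq.collapse}
\end{equation}
\end{itemize}
\end{corollary}

\bigskip

{\bf Remarks.}
1.  The exponent $1/p$ in Corollary~\ref{cor.main}(a) is exact.
Suppose that $\omega$ is bounded, and is equivalent near the origin
to $t\,(\log 1/t)^\gamma$.
Then $w(e^\tau)$ is equivalent to the function that equals
$(1-\tau)^{p\gamma}$ for $\tau\le0$ and $e^{-\tau}$ for $\tau\ge0$,
and this function is convex when $p\gamma\ge1$.
So $\omega(L_p)$ embeds in $L_p$ if and only if $\gamma\ge1/p$.

2.  The same problem is thereby solved for every closed linear subspace
$V$ of $L_p$.
By Rosenthal's theorem \cite{Rosenthal_73},
either $V$ contains a subspace isomorphic to $\ell_p$,
or else $V$ is isomorphic to a subspace of $L_r$ for some $r\in(p,2)$.
Recall that $\omega(\lambda t)\le\lambda\,\omega(t)$ for $\lambda\ge1$,
so that isomorphisms remain bi-Lipschitz after transformation.
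In the first case, \eqref{eq.distortion} shows that
$\omega(V)$ embeds in $L_p$ exactly when $\Lambda_p(\omega)<\infty$.
In the second case, Theorem~\ref{thm.MN}(a) shows that it always does.
Thus the truncation of $V$ embeds in $L_p$
if and only if $V$ contains no copy of $\ell_p$.

3.  The Euclidean cone over a metric space $(\M,d)$ contains a copy of $\M$
with the metric $2\sin(\frac12\min(d,\pi))$,
which is equivalent to a truncation.
Hence the Euclidean cone over $L_p$ does not embed in $L_p$ when $1<p<2$.
For $p=1$ it does \cite{Mendel_15}.
\done

We turn now to the inequality on which the necessity of (b) rests.
Like the metric cotype and metric $X_p$ inequalities
\cite{Mendel_08,Naor_16}, it compares random increments of a function
on a torus; but it involves many step lengths at once.
Let $S_k$ be the position after $k$ steps of simple random walk on $\Z^n$,
i.e.\ the sum of $k$ independent vectors,
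each uniform on $\{\pm e_1,\ldots,\pm e_n\}$.
Let $Z$ be an independent uniform point of the torus $(\R/L\Z)^n$,
where $L>0$ is arbitrary.
For a function $f$ on the torus, write $\Delta_y f(z)=f(z+y)-f(z)$ and
\begin{equation}
   \Psi_f(k,\delta) \;=\;
   \frac{\E\,|\Delta_{\delta S_k} f(Z)|^p}{k\,\delta^p} \;.
\end{equation}

\begin{proposition}
 \label{prop.walk}
Let $1<p<2$, let $m,\ell\ge1$ be integers,
and let $n$ be a multiple of $2^{m+\ell}$.
Then, for every real-valued $C^1$ function $f$ on $(\R/L\Z)^n$
and all $\delta_1,\ldots,\delta_m>0$,
\begin{equation}
   \sum_{j=1}^m \Psi_f(2^j,\delta_j)
   \;\le\;
   C \sum_{j=1}^m \Psi_f(2^{j+\ell},\delta_j)
   \:+\: \frac{C\ell}{n} \sum_{i=1}^n \E\,|\partial_i f(Z)|^p \;.
 \label{eq.walk}
\end{equation}
\end{proposition}

\noindent
The point is that the last term does not grow with the number $m$ of scales.

\proofof{Proposition~\ref{prop.walk}}
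In the first three steps we fix $j$ and put
$k=2^j$, $K=2^\ell$ and $\delta=\delta_j$.
Let $X$ and $Y$ be distributed as $\delta S_k$ and $\delta S_{Kk}$,
respectively, with $X,Y,Z$ independent.

\medskip

{\em Step 1: Separating the linear part.}\/
For $\lambda>0$ let $U_\lambda=e^{i\lambda f}$,
and let $\widehat{U}_\lambda(\xi)$ be its Fourier coefficients,
where $\xi\in(2\pi/L)\Z^n$.
We have $\E\cos(\xi\cdot\delta S_r)=\chi(\xi)^r$ with
$\chi(\xi)=n^{-1}\sum_i\cos(\delta\xi_i)$.
Since $k$ is even, $\chi(\xi)^k$ belongs to $[0,1]$.
Let $\mu$ be the image of the weights $|\widehat{U}_\lambda(\xi)|^2$
under the map $\xi\mapsto\chi(\xi)^k$.
Then Parseval's identity expresses the increments of $U_\lambda$
through the moments of this measure on $[0,1]$:
\begin{subequations}
\begin{align}
   \E\,|\Delta_X U_\lambda(Z)|^2 &\;=\; 2\int (1-v)\,d\mu(v) \\
   \E\,|\Delta_Y U_\lambda(Z)|^2 &\;=\; 2\int (1-v^K)\,d\mu(v) \\
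   \E\,|\Delta_X\Delta_Y U_\lambda(Z)|^2 &\;=\; 4\int (1-v)(1-v^K)\,d\mu(v) \;.
\end{align}
\end{subequations}
For $0\le v\le1$ we have $1-v^K\ge K(1-v)v^K$, and hence
\begin{equation}
   1-v \;\le\; \frac{1-v^K}{K} \,+\, (1-v)(1-v^K) \;.
\end{equation}
Therefore
\begin{equation}
   \E\,|\Delta_X U_\lambda(Z)|^2 \;\le\;
   \frac1K\,\E\,|\Delta_Y U_\lambda(Z)|^2
   \,+\, \frac12\,\E\,|\Delta_X\Delta_Y U_\lambda(Z)|^2 \;.
 \label{eq.split}
\end{equation}
Now $|\Delta_y U_\lambda|=|e^{i\lambda\Delta_y f}-1|$.
We use the classical fact (see \cite{Schoenberg_38b}), immediate by scaling,
that $\int_0^\infty|e^{i\lambda t}-1|^2\lambda^{-1-p}\,d\lambda$
is a finite positive multiple of $|t|^p$.
Integrating \eqref{eq.split} against $\lambda^{-1-p}\,d\lambda$, we obtain
\begin{equation}
   \Psi_f(k,\delta) \;\le\; \Psi_f(Kk,\delta) \,+\, \frac{C\,\E J}{k\delta^p} \;,
   \qquad
   J \;=\; \int\limits_0^\infty |\Delta_X\Delta_Y U_\lambda(Z)|^2 \,
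        \frac{d\lambda}{\lambda^{1+p}} \;.
 \label{eq.step1}
\end{equation}

\medskip

{\em Step 2: A pointwise bound on $J$.}\/
At each point $z$ of the torus, rank the coordinates $i$
in decreasing order of $|\partial_i f(z)|$, breaking ties by the index.
Write
\begin{equation}
   \nabla f(z) \;=\; g_1(z)+g_2(z)+g_3(z) \;,
\end{equation}
where $g_1$ keeps the coordinates of rank at most $n/(Kk)$,
$g_3$ keeps those of rank greater than $n/k$, and $g_2$ keeps the rest.\footnote{
   Cutting a rearrangement at the $(1/k)$-quantile is a standard device
   for estimating sums of $k$ independent random variables:
   see e.g.\ \cite{Johnson_89}.
}
These are bounded Borel vector fields.
Fix the values of $X,Y,Z$, and for $0\le\tau\le1$ put
\begin{subequations}
\begin{align}
   A_r(\tau) &\;=\; |X\cdot g_r(Z+\tau X)| \,+\, |X\cdot g_r(Z+Y+\tau X)|
       \qquad (r=1,2,3) \\
   B(\tau) &\;=\; |\Delta_Y f(Z+\tau X)| \\
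   \Gamma(\tau) &\;=\; \Delta_Y U_\lambda(Z+\tau X) \;.
\end{align}
\end{subequations}
Then $\Gamma$ is a $C^1$ curve in $\C$ that satisfies
\begin{equation}
   |\Gamma| \;\le\; \min(2,\lambda B) \;, \qquad
   |\Gamma'| \;\le\; \lambda\,(A_1+A_2+A_3) \;.
\end{equation}
The quantity to be estimated is
$d=|\Gamma(1)-\Gamma(0)|=|\Delta_X\Delta_Y U_\lambda(Z)|$, which is at most 4.

Suppose that $d>0$.
One endpoint of the curve has modulus at least $d/2$.
Follow the curve from this endpoint until it first reaches
distance $d/4$ from it.
This gives an interval $I$ on which $|\Gamma|\ge d/4$
and for which $\int_I|\Gamma'|\ge d/4$.
So either $\lambda\int_I A_1\ge d/8$,
in which case $\lambda\int_I|\Gamma|A_1\ge d^2/32$,
or else $\lambda\int_I(A_2+A_3)\ge d/8$.
In both cases, and trivially when $d=0$,
\begin{equation}
   d^2 \;\le\; 32\,\lambda\int_0^1 \min(2,\lambda B)\,A_1\,d\tau
   \:+\: \min\Bigl(4,\; 8\lambda\int_0^1 (A_2+A_3)\,d\tau\Bigr)^{2} \;.
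 \label{eq.curve}
\end{equation}
Because $1<p<2$, we have for all $t\ge0$
\begin{equation}
   \int\limits_0^\infty \min(2,\lambda t)\,\frac{d\lambda}{\lambda^{p}}
   \;\le\; C\,t^{p-1} \;, \qquad
   \int\limits_0^\infty \min(4,8\lambda t)^2\,\frac{d\lambda}{\lambda^{1+p}}
   \;\le\; C\,t^{p} \;.
\end{equation}
Integrating \eqref{eq.curve} in $\lambda$ and using Jensen's inequality,
we find
\begin{equation}
   J \;\le\; C\int_0^1 \bigl( B^{p-1}A_1 + A_2^p + A_3^p \bigr)\,d\tau \;.
 \label{eq.step2}
\end{equation}

\medskip

{\em Step 3: Averaging.}\/
For each fixed $\tau$, the triple $(X,Y,Z+\tau X)$
has the same law as $(X,Y,Z)$.
So does the triple $(X,-Y,Z+Y)$,
and this substitution leaves $|\Delta_Y f(Z)|$ unchanged.
Hence \eqref{eq.step2} gives
\begin{equation}
   \E J \;\le\; C\,\E\Bigl[ |\Delta_Y f(Z)|^{p-1}\,|X\cdot g_1(Z)|
      \,+\, |X\cdot g_2(Z)|^p \,+\, |X\cdot g_3(Z)|^p \Bigr] \;.
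 \label{eq.EJ}
\end{equation}
We can now average over $X$ with $Y$ and $Z$ held fixed;
call this average $\E_X$.
Let $\eta(v)$, for $0<v\le1$, be the value of $|\partial_i f(Z)|$
at the coordinate of rank $\lceil nv\rceil$,
and let $\bar\eta(v)=v^{-1}\int_0^v\eta$.
Both functions are nonincreasing, and
\begin{equation}
   \int_0^1\eta^p \;=\; \frac1n\sum_{i=1}^n|\partial_i f(Z)|^p \;.
 \label{eq.eta}
\end{equation}
Given $Z$, each $X\cdot g_r(Z)$ is a sum of $k$ independent symmetric terms.
It follows that
\begin{subequations}
\begin{align}
   \E_X|X\cdot g_1(Z)| &\;\le\; k\delta\int_0^{1/(Kk)}\!\eta
       \;=\; \frac{\delta}{K}\;\bar\eta\Bigl(\frac{1}{Kk}\Bigr) \\
   \E_X|X\cdot g_2(Z)|^p &\;\le\; k\delta^p\int_{1/(Kk)}^{1/k}\eta^p \\
   \E_X|X\cdot g_3(Z)|^p &\;\le\;
       \Bigl(k\delta^2\int_{1/k}^1\eta^2\Bigr)^{p/2} \;.
\end{align}
\end{subequations}
The first line is the triangle inequality.
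The second uses
$\E|\sum\pm t_i|^p\le(\sum t_i^2)^{p/2}\le\sum|t_i|^p$
for independent random signs.
The third bounds the $p$th moment by the second moment.
Insert these estimates into \eqref{eq.EJ}, and apply $s^{p-1}t\le s^p+t^p$
with $s=|\Delta_Y f(Z)|$ and $t=\delta\,\bar\eta(1/(Kk))$.
Together with \eqref{eq.step1} this yields
\begin{equation}
   \Psi_f(2^j,\delta_j) \;\le\;
   C\,\Psi_f(2^{j+\ell},\delta_j) \,+\, C\,\E\,[P_j+Q_j+R_j] \;,
 \label{eq.step3}
\end{equation}
where
\begin{equation}
   P_j = \frac{\bar\eta(2^{-j-\ell})^p}{2^{j+\ell}} \,, \quad
   Q_j = \int_{2^{-j-\ell}}^{2^{-j}}\eta^p \,, \quad
   R_j = 2^{-j(1-p/2)}\Bigl(\int_{2^{-j}}^1\eta^2\Bigr)^{p/2} .
\end{equation}
Note that the step lengths $\delta_j$ have disappeared from these three terms.

\medskip

{\em Step 4: Summing over $j$.}\/
Every nonincreasing function $\phi\ge0$ on $(0,1]$ satisfies
$\sum_{i\ge1}2^{-i}\phi(2^{-i})\le2\int_0^1\phi$.
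Since $p>1$, Hardy's inequality therefore gives
\begin{equation}
   \sum_j P_j \;\le\; 2\int_0^1\bar\eta^p \;\le\; C\int_0^1\eta^p \;.
\end{equation}
No point lies in more than $\ell$ of the intervals $(2^{-j-\ell},2^{-j}]$, so
\begin{equation}
   \sum_j Q_j \;\le\; \ell\int_0^1\eta^p \;.
\end{equation}
Finally, $\int_{2^{-j}}^1\eta^2\le\sum_{i=1}^j2^{-i}\eta(2^{-i})^2$.
Since $p<2$, the map $t\mapsto t^{p/2}$ is subadditive, and
\begin{align}
   \sum_j R_j
   &\;\le\; \sum_{i\ge1}2^{-ip/2}\,\eta(2^{-i})^p\sum_{j\ge i}2^{-j(1-p/2)}
      \nonumber \\
   &\;\le\; C\sum_{i\ge1}2^{-i}\eta(2^{-i})^p
    \;\le\; C\int_0^1\eta^p \;.
\end{align}
Summing \eqref{eq.step3} over $j$ and recalling \eqref{eq.eta},
we arrive at \eqref{eq.walk}.
\done

Next we transfer this inequality from smooth functions on the torus
to arbitrary maps on the lattice.

\begin{proposition}
 \label{prop.lattice}
Let $1<p<2$, let $m\ge\ell\ge1$ be integers, and let
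$n=4^m$, $s\ge8^{m/p}$ and $u=2^{\ell/p}s$.
Let $\Omega$ be a metric transform, and let $\rho\ge0$.
Suppose that $F\colon\Z^n\to L_p$ satisfies
$\|F(y)-F(z)\|\le\Omega(\|y-z\|_p)$ for all $y,z$,
and $\|F(y)-F(z)\|\ge\rho$ whenever $\|y-z\|_p\ge s$.  Then
\begin{equation}
   \frac{\rho^p}{s^p} \;\le\;
   C\,\Bigl[ \frac{\Omega(u)^p}{u^p} \,+\, \frac{\ell}{m}\,\Omega(1)^p \Bigr] \;.
 \label{eq.lattice}
\end{equation}
\end{proposition}

\proofof{Proposition~\ref{prop.lattice}}
We first make $F$ periodic and smooth.
Let $N=\lceil2^{m+4}s\rceil$, and let $\kappa\colon\Z^n\to\{0,\ldots,N\}^n$
replace each coordinate by its distance to $2N\Z$.
This folding map does not increase $\ell_p$ distances.
Let $\varphi(v)=\cos^2(\pi v/2)$ for $|v|\le1$ and $\varphi(v)=0$ otherwise.
The integer translates of $\varphi$ form a $C^1$ partition of unity on $\R$.
Define
\begin{equation}
   f(z) \;=\; \sum_{q\in\Z^n} F(\kappa(q)) \prod_{i=1}^n\varphi(z_i-q_i) \;.
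\end{equation}
This is a function on $(\R/2N\Z)^n$, and it is a linear combination
of finitely many elements of $L_p$ with $C^1$ coefficients.
We can therefore apply Proposition~\ref{prop.walk} at each point of $[0,1]$
and integrate.
So \eqref{eq.walk} holds for $f$, with $L_p$ norms in place of absolute values.

The value $f(z)$ is a convex combination of the vectors $F(\kappa(q))$
with $q-\lfloor z\rfloor\in\{0,1\}^n$.
For $y\in\Z^n$, the increment $\Delta_y f(z)$ is a convex combination
of vectors $F(\kappa(q+y))-F(\kappa(q))$.
And $\partial_i f(z)$ is a convex combination of vectors
$F(\kappa(q+e_i))-F(\kappa(q))$, multiplied by a number in $[0,\pi/2]$.
Consequently
\begin{subequations}
\begin{align}
   \|f(z)-F(\kappa(\lfloor z\rfloor))\|
        &\;\le\; \Omega(n^{1/p}) \;\le\; n^{1/p}\,\Omega(1) \label{eq.f.a} \\
   \|\Delta_y f(z)\| &\;\le\; \Omega(\|y\|_p) \qquad (y\in\Z^n) \label{eq.f.b} \\
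   \|\partial_i f(z)\| &\;\le\; (\pi/2)\,\Omega(1) \;. \label{eq.f.c}
\end{align}
\end{subequations}
We take the integer step lengths $\delta_j=\lceil2^{-j/p}s\rceil$
for $1\le j\le m$.  Since $2^{-j/p}s\ge1$, they satisfy
\begin{equation}
   s^p \;\le\; 2^j\delta_j^p \;\le\; (2s)^p \;.
 \label{eq.delta}
\end{equation}

Consider first the right-hand side of \eqref{eq.walk}.
The coordinates of $S_r$ are integers, so
$\E\|S_r\|_p^p\le\E\|S_r\|_2^2=r$.
Concavity and monotonicity give $\Omega(t)^p\le\Omega(u)^p\,(1+t^p/u^p)$
for all $t\ge0$.
Using \eqref{eq.f.b} and $2^{j+\ell}\delta_j^p\ge u^p$, we get
\begin{equation}
   \Psi_f(2^{j+\ell},\delta_j) \;\le\;
   \Omega(u)^p\,\Bigl(\frac{1}{2^{j+\ell}\delta_j^p}+\frac{1}{u^p}\Bigr)
   \;\le\; \frac{2\,\Omega(u)^p}{u^p} \;.
 \label{eq.upper}
\end{equation}

Now consider the left-hand side, and let $k=2^j$ and $q=\lfloor Z\rfloor$.
The probability that two of the $k$ steps of the walk use the same coordinate
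is at most $k^2/(2n)\le1/2$.
The probability that some step uses a coordinate $i$
with ${\rm dist}(q_i,N\Z)<\delta_j$ is at most $2k\delta_j/N\le1/4$.
Outside these two events,
\begin{equation}
   \|\kappa(q+\delta_jS_k)-\kappa(q)\|_p \;=\; k^{1/p}\delta_j \;\ge\; s \;,
\end{equation}
and then \eqref{eq.f.a} gives
$\rho\le\|\Delta_{\delta_jS_k}f(Z)\|+2n^{1/p}\Omega(1)$.
As this happens with probability at least $1/4$, we have
$\rho^p\le C\,[k\delta_j^p\,\Psi_f(k,\delta_j)+n\,\Omega(1)^p]$.
Divide by $s^p$, and use \eqref{eq.delta} and $n/s^p\le2^{-m}\le1/m$:
\begin{equation}
   \frac{\rho^p}{s^p} \;\le\;
   C\,\Bigl[\Psi_f(2^j,\delta_j)\,+\,\frac{\Omega(1)^p}{m}\Bigr] \;.
\end{equation}
We average this over $j=1,\ldots,m$ and apply
\eqref{eq.walk}, \eqref{eq.upper} and \eqref{eq.f.c}.
The result is \eqref{eq.lattice}.
\done

\proofof{Theorem~\ref{thm.main}}
(a) $\Longrightarrow$ (b):
Since $L_p$ contains $\ell_p$ isometrically,
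we have $c_p(\omega(\ell_p))\le c_p(\omega(L_p))$.
Suppose that $F\colon\ell_p\to L_p$ satisfies
\begin{equation}
   \omega(\|y-z\|) \;\le\; \|F(y)-F(z)\| \;\le\; D\,\omega(\|y-z\|) \;.
\end{equation}
We shall show that $\Lambda_p(\omega)\le CD^p$, in other words that
\begin{equation}
   w(x) \;\le\; CD^p\,[\theta\,w(x_0)+(1-\theta)\,w(x_1)]
 \label{eq.chord}
\end{equation}
whenever $x_0<x_1$, $0<\theta<1$ and $x=x_0^\theta x_1^{1-\theta}$.
After dilating the arguments of $F$ and $\omega$ by $x_0^{1/p}$,
we may assume that $x_0=1$.
Then $\theta/(1-\theta)=\log(x_1/x)/\log x$.

Two cases are trivial.
If $x_1\le2x$, then $w(x)\le2w(x_1)\le2w(1)$;
and if $\theta\ge1/20$, then $w(x)\le w(1)\le20\,\theta\,w(1)$.
Either of these implies \eqref{eq.chord}.
In the remaining case we have $\log_2x>19\log_2(x_1/x)>19$.  Put
\begin{equation}
   m \;=\; \lfloor \tfrac13\log_2x \rfloor \;, \qquad
   \ell \;=\; \lceil \log_2(x_1/x) \rceil \;, \qquad
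   s \;=\; x^{1/p} \;.
\end{equation}
Then $m\ge\frac16\log_2x$ and $\ell\le2\log_2(x_1/x)$, so that
$\ell/m\le12\,\theta/(1-\theta)\le13\,\theta<1$.
Apply Proposition~\ref{prop.lattice} to the restriction of $F$ to $\Z^n$,
with $\Omega=D\omega$ and $\rho=\omega(s)$.  It gives
\begin{equation}
   w(x) \;\le\; CD^p\,[\,w(2^\ell x)+13\,\theta\,w(1)\,] \;.
\end{equation}
Since $2^\ell x\ge x_1$ and $1-\theta\ge19/20$, we obtain \eqref{eq.chord}.

\medskip

(b) $\Longrightarrow$ (c):
Let $v$ be the largest minorant of $w$ that is convex in $\log x$.
Its value at $x$ is the infimum of $\theta\,w(x_0)+(1-\theta)\,w(x_1)$
over all representations $x=x_0^\theta x_1^{1-\theta}$ with $0\le\theta\le1$.
Hence
\begin{equation}
   v \;\le\; w \;\le\; \Lambda_p(\omega)\,v \;.
 \label{eq.vw}
\end{equation}
(Conversely, if $w$ is equivalent to a convex function of $\log x$,
then \eqref{def.Lambda} is plainly finite; so the two forms of (b) agree.)
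The function $v$ is nonincreasing,
being convex in $\log x$ and bounded as $x\to\infty$.
For $c>1$, the function $v(x/c)/c$ is convex in $\log x$
and is at most $w(x/c)/c\le w(x)$, so it is at most $v(x)$.
This means that $x\,v(x)$ is nondecreasing.
Now let $a=v(\infty)$ and $g(x)=-x\,v'(x)$, where $v'$ is the right derivative.
Then $g$ is nonincreasing, $0\le g\le v$, and
\begin{equation}
   v(x) \;=\; a \,+ \int_x^\infty g(r)\,\frac{dr}{r} \;.
 \label{eq.v}
\end{equation}

The function $x\,g(x)$ need not be monotone, so we replace it by
\begin{equation}
   G(x) \;=\; \sup_{0<r\le x} r\,g(r) \;=\; x\sup_{0<c\le1} c\,g(cx) \;.
\end{equation}
The first formula shows that $G$ is nondecreasing, with $G(x)\le x\,v(x)$
and hence $G(0+)=0$.
The second shows that $G(x)/x$ is nonincreasing.
Furthermore, for $x\le r'\le r$ we have
$r'g(r')=x\,g(r')+(r'-x)\,g(r')\le G(x)+\int_x^r g$.  Thus
\begin{equation}
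   r\,g(r) \;\le\; G(r) \;\le\; G(x)+\int_x^r g \qquad (r\ge x) \;.
\end{equation}
Integrating against $dr/r^2$ and using \eqref{eq.v}, we get
\begin{equation}
   v(x) \;\le\; a \,+ \int_x^\infty G(r)\,\frac{dr}{r^2}
   \;\le\; \frac{G(x)}{x}+v(x) \;\le\; 2\,v(x) \;.
 \label{eq.vG}
\end{equation}
Now apply \eqref{eq.majorant} to $G$.
The constant $b$ vanishes because the integral in \eqref{eq.vG} converges.
So there is a measure $\nu\ge0$ such that
\begin{equation}
   \tfrac12\,G(r) \;\le\; \int\frac{r\sigma}{r+\sigma}\,d\nu(\sigma)
   \;\le\; 2\,G(r) \;.
\end{equation}
Since $\int_x^\infty\sigma\,dr/[r(r+\sigma)]=\log(1+\sigma/x)$,
the function $h$ defined by \eqref{def.h} satisfies $v/2\le h\le4v$.
By \eqref{eq.vw},
\begin{equation}
   \frac{w}{2\Lambda_p(\omega)} \;\le\; h \;\le\; 4\,w \;.
 \label{eq.hw}
\end{equation}

\medskip

(c) $\Longrightarrow$ (a):
Here we superpose the maps of Mendel and Naor \cite{Mendel_04}.
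Let $T$ be a symmetric $p$-stable random variable, with
$\E\,e^{irT}=e^{-|r|^p}$.
Its density is $\asymp(1+|t|)^{-1-p}$ \cite{Zolotarev_86}.
We claim that
\begin{equation}
   \E\,|e^{irT}-1|^p \;\asymp\; r^p\log(1+r^{-p}) \qquad (r>0) \;.
 \label{eq.stable}
\end{equation}
For $r\le1$, the event $|T|\le1/r$ contributes $\asymp r^p\log(1+1/r)$,
and its complement contributes at most $Cr^p$.
For $r\ge1$, the right-hand side lies in $[\log2,1]$,
while the left-hand side is at most $2^p$ and at least
$2^{p-2}\,\E|e^{irT}-1|^2=2^{p-1}(1-e^{-r^p})$.
This proves \eqref{eq.stable}.

Integration against a symmetric $p$-stable L\'evy process gives a linear map
$y\mapsto T_y$, from $L_p$ to the random variables
on a standard probability space with measure ${\mathbb P}$,
such that $T_y$ has the law of $\|y\|\,T$ \cite{Bretagnolle_66}.
Define $F\colon L_p\to L_p\oplus_p L_p(\nu\times{\mathbb P};\C)$ by
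\begin{equation}
   F(y) \;=\; \Bigl( a^{1/p}\,y, \;\:
      \sigma^{1/p}\,\bigl[\exp(i\sigma^{-1/p}T_y)-1\bigr] \Bigr) \;.
\end{equation}
For $y\ne z$ and $x=\|y-z\|^p$, the estimate \eqref{eq.stable} gives
\begin{equation}
   \|F(y)-F(z)\|^p \;=\;
   ax+\int\sigma\:\E\bigl|e^{i(x/\sigma)^{1/p}T}-1\bigr|^p\,d\nu(\sigma)
   \;\asymp\; x\,h(x) \;.
 \label{eq.embedding}
\end{equation}
(Taking $z=0$ shows that $F$ is well defined.)
The measure $\nu$ is locally finite on $(0,\infty)$ because $h$ is finite.
So the target of $F$, after separating real and imaginary parts,
is isomorphic with constant at most $\sqrt2$
to a separable real $L_p$ space,
and such a space is isometric to a subspace of $L_p$.
Since $x\,h(x)$ is equivalent to $x\,w(x)=\omega(\|y-z\|)^p$,
condition (a) follows.

For the particular $h$ in \eqref{eq.hw}, this construction gives
$c_p(\omega(L_p))^p\le C\Lambda_p(\omega)$.
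The first part of the proof gave
$\Lambda_p(\omega)\le C\,c_p(\omega(\ell_p))^p$.
Together they establish \eqref{eq.distortion}.
\done

\proofof{Corollary~\ref{cor.main}}
(a) Take $h$ as in Theorem~\ref{thm.main}(c).
If $\nu=0$, then $w$ is equivalent to a constant.
If $\nu\ne0$, then $h(x)$ is at least a positive multiple of $\log(1/x)$
for small $x$.

(b) For the upper bound, use \eqref{eq.embedding} with $a=0$
and with $\nu$ the unit mass at $\sigma=R^p\log R$.
The ratio $x\log(1+\sigma/x)/\min(x,R^p)$ decreases on $[1,R^p]$
from $\log(1+\sigma)\le C\log R$ to $\log(1+\log R)$.
On $[R^p,\infty)$ it increases, with limit $\log R$.
Hence $c_p(\omega_R(\M))^p\le C\log R/\log\log R$.

For the lower bound we may assume that $R$ is large.
Let $m=\lfloor\frac p3\log_2R\rfloor$, $\ell=\lceil\log_2m\rceil$ and $n=4^m$,
and let $\M=\Z^n\subset\ell_p^n$.
If $\omega_R(\M)$ embeds in $L_p$ with distortion $D$,
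then Proposition~\ref{prop.lattice} with $\rho=s=R$ and $\Omega=D\omega_R$
gives $1\le CD^p\,(2^{-\ell}+\ell/m)$.
So $D^p\ge m/(C\log m)$, as required.

(c) Suppose that $\|F(y)-F(z)\|\le\min(A\|y-z\|,B)$ with $A,B>0$,
and let $\rho$ be the infimum in \eqref{eq.collapse}.
Given $m\ge\ell\ge1$, put $s=8^{m/p}$ and apply
Proposition~\ref{prop.lattice} to the map $q\mapsto F(s_0q/s)$,
with $\Omega(t)=\min(As_0t/s,B)$.  We obtain
\begin{equation}
   \rho^p \;\le\; C\,\Bigl[2^{-\ell}B^p\,+\,\frac{\ell}{m}\,A^ps_0^p\Bigr] \;.
\end{equation}
Letting first $m\to\infty$ and then $\ell\to\infty$ shows that $\rho=0$.
\done

We close with two questions that our argument does not settle.
First, Proposition~\ref{prop.lattice} uses only the values of $F$ on the grid
$\{0,\ldots,N\}^n$, and in the proof of Corollary~\ref{cor.main}(b)
both $N$ and $n$ are bounded by powers of $R$.
So for large $M$ there are $M$-point subsets of $L_p$ whose truncations
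require distortion at least of order $(\log\log M/\log\log\log M)^{1/p}$;
we do not know the true order of growth in $M$.
Second, Theorem~\ref{thm.main} describes the admissible transforms
only up to equivalence.
Which $\omega$ make $\omega(L_p)$ {\em isometric}\/ to a subset of $L_p$
when $1<p<2$?

\end{document}
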